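# Sharp growth asymptotics and generic Morse directions in acylindrically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely generated acylindrically hyperbolic group has purely exponential growth in every word metric, and more generally in every geometric action. For mapping class groups and $\mathrm{Out}(F_n)$ this answers a question of Choi. For word metrics we prove more: the sphere of radius $n$ has $c_n\lambda^n+O(\lambda_0^n)$ elements, with $c_n$ periodic and $\lambda_0<\lambda$. Combined with work of Ding and Yang, our results prove the conjecture of Antolín and Ciobanu that the conjugacy growth series is transcendental. We also show that, in every geometric action of such a group, sublinearly Morse directions are generic for Patterson–Sullivan measures and for random walks.

## 1. Introduction

Throughout, $G$ is a finitely generated acylindrically hyperbolic group, that is, it has a non-elementary acylindrical action on a hyperbolic space [Os]. Examples include non-elementary hyperbolic and relatively hyperbolic groups, mapping class groups of closed surfaces of genus at least two, and $\mathrm{Out}(F_n)$ for $n\ge2$.

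Let $G$ act *geometrically* (properly, cocompactly and isometrically) on a proper geodesic space $Z$, for instance on a Cayley graph. Fix $o\in Z$ and put
$$|g|=d_Z(o,go),\qquad B_n=\{g\in G:|g|\le n\},\qquad \lambda=\lim_n(\#B_n)^{1/n}>1 .$$

### What was known

*Growth.* The growth is *purely exponential* if $\#B_n\asymp\lambda^n$. Coornaert [Co] proved this for hyperbolic groups, whose growth series are rational by Cannon [Ca]. Yang [Ya] proved it when $G$ has an element that is strongly contracting in $Z$.

Strong contraction depends on the metric, and pseudo-Anosov elements can fail to have it in Cayley graphs [RV]. Choi [Ch, Question 1.7] asked whether mapping class groups and $\mathrm{Out}(F_n)$ have purely exponential growth. He noted that for mapping class groups the answer was not known for any generating set.

Ding and Yang [DY2] recently proved exponential genericity of Morse elements and growth tightness for all word metrics on all acylindrically hyperbolic groups. They also proved that the number of conjugacy classes meeting $B_n$ is comparable to $\#B_n/n$. They record purely exponential growth as open [DY1, DY2].

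*Generic directions.* Gekhtman, Qing and Rafi [GQR] proved that sublinearly Morse directions are generic in rank-one CAT(0) spaces and in Teichmüller space, for both Patterson–Sullivan and stationary measures. Qing and Yang [QY] extended the Patterson–Sullivan statement to statistically convex-cocompact actions with a strongly contracting element. The random walk statement is known for mapping class groups and relatively hyperbolic groups [QRT], for CAT(0) admissible groups [NQ], and, by work of Choi discussed in [GQR], in the presence of contracting elements.

### Results

None of the following results assumes any contraction in $Z$.

**Theorem A.** *For every geometric action of $G$ there is $C$ such that*
$$C^{-1}\lambda^n\le \#B_n\le C\lambda^n\qquad\text{for all } n\ge0.$$

This answers Choi's question for every generating set. It also applies to any closed Riemannian manifold with acylindrically hyperbolic fundamental group, with no curvature assumption. Balls of radius $R\ge1$ in the universal cover have volume $\asymp e^{hR}$, where $h$ is the volume entropy.

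**Theorem B.** *Let $S$ be any finite symmetric generating set of $G$, let $\Sigma_n$ be the sphere of radius $n$, and let $\lambda$ be the growth rate. The growth series $\mathcal G(z)=\sum_n\#\Sigma_n\,z^n$ extends meromorphically to a disc of radius greater than $1/\lambda$. Its poles of modulus $1/\lambda$ are simple, and each has the form $\zeta/\lambda$ with $\zeta$ a root of unity. Consequently there are a periodic sequence $c_n\ge1$ and a number $\lambda_0<\lambda$ such that*
$$\#\Sigma_n=c_n\lambda^n+O(\lambda_0^n).$$

As far as I know, Theorem B is new even for relatively hyperbolic groups with arbitrary generating sets.

The sequence $c_n$ need not be constant. In $\mathbb Z/2*\mathbb Z/3$ with the standard generators, $\#\Sigma_{2m}=2\cdot2^m$ and $\#\Sigma_{2m+1}=3\cdot 2^m$ for $m\geq1$. The series $\mathcal G$ need not be rational either, as $H*\mathbb Z$ shows when $H$ has intermediate growth.

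**Corollary C.** *For every finite symmetric generating set of $G$, the number of conjugacy classes meeting $B_n$ is $\asymp\lambda^n/n$, and the conjugacy growth series is transcendental over $\mathbb Q(z)$.*

Transcendence was conjectured by Antolín and Ciobanu, who proved it for hyperbolic groups [AC]. The strongly contracting case is in [GY]. Ding and Yang [DY2] reduced the conjecture to purely exponential growth, so our contribution to Corollary C is Theorem A.

**Theorem D.** *Consider any geometric action of $G$ on $Z$.*

1. *Let $\nu$ be a Patterson–Sullivan measure on the horofunction boundary of $Z$. For $\nu$-almost every $\xi$, every geodesic ray from $o$ towards $\xi$ is $\kappa$-Morse for $\kappa(t)=\log(e+t)$.*
2. *Let $\mu$ be a probability measure on $G$ with finite first moment whose support generates $G$ as a semigroup. There is a sublinear function $\kappa$ such that almost every sample path converges to the $\kappa$-Morse boundary $\partial_\kappa Z$, and $\partial_\kappa Z$ with the hitting measure is the Poisson boundary of $(G,\mu)$. If $\mu$ is finitely supported, one can take $\kappa(t)=\log(e+t)$.*

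The terms in Theorem D are defined in Section 7.

### Method

We follow geodesics of $Z$ through an auxiliary quasi-tree. We single out *pivots*, places from which a geodesic makes linear progress in the quasi-tree at every scale and in both directions. Three facts drive the proofs.

- Every competing geodesic passes near a pivot.
- Long stretches without pivots are exponentially rare.
- Only finitely much information about normal forms crosses a pivot.

Together they give a finite matrix renewal equation for the growth series.

Pivots are modelled on the cone points of Ornstein–Zernike theory [CIV], and the finiteness argument on Cannon's cone types [Ca]. Lemma 2.2 is a form of Sisto's geometric separation [Si, MS]. Lemma 3.1 and Proposition 3.3 are versions of the anchored length estimate and the growth gap of Ding and Yang [DY2]. We include short proofs, using the same insertion strategy, because we need them for all geometric actions. Only Corollary C depends logically on [DY2].

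## 2. Paths and the quasi-tree

The letter $C$ denotes constants that may change from line to line.

### Paths

Put $d(x,y)=|x^{-1}y|$ for $x,y\in G$. Choose an integer $r\ge1$ such that $Go$ is $r$-dense in $Z$. The sequence $\#B_{n+2r}$ is submultiplicative, so $\lambda$ exists and
$$\#B_{n+2r}\ge\lambda^n. \tag{1}$$
We have $\lambda>1$ because $G$ contains a non-abelian free group.

Let $S=B_{2r+1}$ and $D=2r+1$. A *path* is a sequence $P=(x_0,\dots,x_n)$ in $G$ with $x_{i-1}^{-1}x_i\in S$. We write $P(i)=x_i$ and $|P|=n$. Vertices of a path always carry their index. We call $P$

- a *geodesic* if $\big|d(x_i,x_j)-|i-j|\big|\le D$ for all $i,j$;
- *$K$-tame* if $|i-j|\le K\,d(x_i,x_j)+K$ for all $i,j$.

Approximating a geodesic of $Z$ by orbit points gives a geodesic of length $\lfloor|g|\rfloor+1$ from $1$ to any $g$. Let $\Sigma_n$ be the set of endpoints of geodesics of length $n$ from $1$. Then
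$$\Sigma_n\subset B_{n+D},\qquad B_n\subset\bigcup_{m\le n+D}\Sigma_m .$$

Sections 2–4 use only two properties of $S$ and $D$: any two elements are joined by a geodesic, and each step of a path has $d$-length at most $\Lambda=D+1$. So for a word metric these sections also apply with the given generating set and $D=0$. We make that choice in Section 6.

### The quasi-tree

By Balasubramanya's theorem [Ba], $G$ has a generating set $Y$ such that $X=\mathrm{Cay}(G,Y)$ is quasi-isometric to a tree and the action on $X$ is non-elementary and acylindrical. Adding finitely many generators changes the metric only in a bi-Lipschitz way, so we may assume $S\subset Y$.

Let $\rho$ be the metric of $X$, and write $\rho(g)=\rho(1,g)$. Along any path $\rho(x_i,x_j)\le|i-j|$. Hence $\rho\le d+D$. Acylindricity says:

> For each $a$ there are $W$ and $N$ such that, whenever $\rho(u)\ge W$, at most $N$ elements of $G$ move both $1$ and $u$ by $\rho$-distance at most $a$.

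The following tree approximation is standard.

**Lemma 2.1.** *There are a simplicial tree $T$, an integer $\Delta\geq1$ and a map $\pi$ from $G$ to the vertices of $T$ such that*
$$\rho(x,y)-\Delta\le d_T(\pi x,\pi y)\le\rho(x,y).$$

*Proof.* By the bottleneck property of quasi-trees [Ma, Ba], there is an integer $\Delta_0$ such that every edge path in $X$ passes within $\Delta_0$ of every point on a geodesic of $X$ joining its endpoints.

Declare $x\sim y$ if $\rho(x)=\rho(y)=n$ and $x,y$ are connected in the subgraph spanned by $\{z:\rho(z)\ge n\}$. Call $n$ the level of the class. Each class of level $n\ge1$ is adjacent to exactly one class of level $n-1$, and to no other class of level $n$. So the classes form a tree $T$, and the quotient map $\pi$ is $1$-Lipschitz.

Suppose $x\sim y$ have level $n>\Delta_0$. Let $m$ be the point at distance $\Delta_0+1$ from $x$ on an $X$-geodesic $[1,x]$. Consider the edge path that follows $[1,y]$ and then goes from $y$ to $x$ at levels at least $n$. It passes within $\Delta_0$ of $m$, necessarily at a point of $[1,y]$. That point has level at least $n-2\Delta_0-1$. So $\rho(x,y)\le\Delta:=4\Delta_0+2$. The same bound is trivial when $n\le\Delta_0$.

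Finally, for arbitrary $x,y$, the $X$-geodesics from $x$ and $y$ to $1$ both meet the class that is the nearest common ancestor of $\pi x$ and $\pi y$. This gives the lower bound. ∎

The map $\pi$ need not be equivariant. Write $(x|y)_z$ for the Gromov product of $\rho$, and $\langle x|y\rangle_z$ for the Gromov product of the images in $T$. The latter is the distance from $\pi z$ to the segment $[\pi x,\pi y]$. The two products differ by at most $\Delta$. With $\delta=2\Delta$ we therefore have
$$\langle x|z\rangle_w\ge\min\{\langle x|y\rangle_w,\langle y|z\rangle_w\},\qquad (x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta. \tag{2}$$

A path $P$ *covers* a segment $J\subset T$ if $\pi P$ contains every vertex of $J$. Every path from $x$ to $y$ covers $[\pi x,\pi y]$.

**Lemma 2.2 (crossing).** *There is $W$ such that for every $K$ there is an integer $R_0(K)$ with the following property. Suppose that paths $P,Q$ cover a segment $J$, with $|J|\ge W$ and $|P|+|Q|\le K|J|$. Then there are $p\in P$ and $q\in Q$ with $\pi p=\pi q\in J$ and $d(p,q)\le R_0(K)$.*

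*Proof.* Take an integer $W\geq1$ given by acylindricity for $a=2\Delta$. Choose vertices $v_0,\dots,v_m$ in order along $J$, spaced $W$ apart, with $m\ge|J|/(2W)$. After reversing the paths if necessary, $P$ and $Q$ visit these vertices in order, at vertices $p_i$ and $q_i$. For some $i$, both subpaths $P[p_i,p_{i+1}]$ and $Q[q_i,q_{i+1}]$ have length at most $2KW$.

Put $u=p_i^{-1}p_{i+1}$, $u'=q_i^{-1}q_{i+1}$ and $g=p_i^{-1}q_i$. The pair $(u,u')$ lies in a finite set depending only on $K$. Moreover $\rho(u')\ge W$ and
$$\rho(1,g)\le\Delta,\qquad\rho(u,gu')\le\Delta .$$
If $g_0$ and $g$ both satisfy these inequalities for the same $(u,u')$, then $g_0^{-1}g$ moves $1$ and $u'$ by at most $2\Delta$. So there are finitely many solutions for each pair. Thus $g$ lies in a finite set depending only on $K$. ∎

**Lemma 2.3 (bottlenecks).** *For each $K\ge1$ there is $R_1$ with the following property. Let $P$ be a path, $u$ an index of $P$, and $A\ge1$. Suppose that*
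$$t-s\le K\rho(P(s),P(t))+A\qquad\text{whenever } s\le u\le t.$$
*Then every $K$-tame path $Q$ with the same endpoints as $P$ passes within $d$-distance $R_1A$ of $P(u)$.*

*Proof.* Let $R=R_0(12K^2\Lambda)$. Let $P^-$ and $P^+$ be the parts of $P$ before and after $P(u)$, both including $P(u)$. Let $q$ be the last vertex of $Q$ within $R$ of $P^-$. Let $q'$ be the first vertex at or after $q$ within $R$ of $P^+$. Then no vertex strictly between $q$ and $q'$ is within $R$ of $P$.

Choose $s\le u\le t$ with $d(q,P(s))\le R$ and $d(q',P(t))\le R$, and put $m=t-s$. Suppose that $m\ge2A$ and that $m$ is sufficiently large in terms of $K$. The segment $[\pi P(s),\pi P(t)]$ has length at least $m/(2K)-\Delta$. Remove length $R+D+1$ from each end to obtain a segment $J$ with $|J|\ge m/(4K)\ge W$.

Both $P[s,t]$ and $Q[q,q']$ cover $J$, and $\pi q,\pi q'\notin J$. Their total length is at most
$$m+K(\Lambda m+2R)+K\le3K\Lambda m\le12K^2\Lambda|J|.$$
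Lemma 2.2 now gives a vertex strictly between $q$ and $q'$ that is within $R$ of $P$, a contradiction.

So $m\le\max\{2A,C(K)\}$. Since $d(q,P(u))\le R+\Lambda m$, the lemma follows. ∎

Call a path $P$ *$K$-escaping* if $t\le K\rho(P(0),P(t))+K$ for all $t$.

**Lemma 2.4.** *Let $K\geq1$, and let $P,P'$ be $K$-escaping paths from $x$ to $y$ and $y'$ respectively.*

1. *If $(y|y')_x\le a$, then every geodesic from $y$ to $y'$ passes within $d$-distance $R_2(K,a)$ of $x$.*
2. *There are constants $a_K$ and $R_3(K)$ such that, if $(y|y')_x>a_K$, then $d(P(s),P'(s'))<s+s'$ for some $s,s'\le R_3(K)$.*

*Proof.* (1) Let $t_0=K(a+2\Delta+2)$. From time $t_0$ on, $\pi P$ stays at distance at least $a+\Delta+1$ from $\pi x$. So $\langle P(s)|y\rangle_x>a+\Delta$ for $s\ge t_0$, and likewise for $P'$. Since $\langle y|y'\rangle_x\le a+\Delta$, the first inequality in (2) gives $\langle P(s)|P'(s')\rangle_x\le a+\Delta$ when $s,s'\ge t_0$.

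We always have $(P(s)|P'(s'))_x\le\min\{s,s'\}$. Hence $(P(s)|P'(s'))_x\le t_0$ for all $s,s'$. It follows that
$$s+s'\le K\rho(P(s),P'(s'))+2Kt_0+2K .$$
Apply Lemma 2.3, with constant $\max\{K,D\}$, to the reverse of $P$ followed by $P'$.

(2) Take an integer $j>\max\{W,\Delta,R_0(6K)\}$ and put $a_K=2j+\Delta$. The segments $[\pi x,\pi y]$ and $[\pi x,\pi y']$ share an initial segment of length $2j$. Let $J$ be its second half.

Both paths reach the far end of $J$ by time $K(2j+\Delta)+K\le3Kj$. Lemma 2.2 gives $s,s'\in[j,3Kj]$ with $d(P(s),P'(s'))\le R_0(6K)<j$. ∎

## 3. Slow elements are exponentially rare

**Lemma 3.1.** *For each $\eta>0$, the following holds for all sufficiently large $\ell$. If a geodesic is cut at vertices $z_0,\dots,z_k$ into $k\geq1$ consecutive pieces of length at most $\ell$, then*
$$\sum_{i=1}^k\rho(z_{i-1},z_i)\le\rho(z_0,z_k)+\eta k\ell .$$

*Proof.* Put $J_i=[\pi z_{i-1},\pi z_i]$ for $1\le i\le k$, and $J_0=[\pi z_k,\pi z_0]$. We claim that $|J_i\cap J_j|\le\eta\ell/8$ for $1\le i<j\le k$.

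Otherwise $J_i\cap J_j$ contains a segment $J$ of length at least $\eta\ell/20$ at distance at least $\eta\ell/20$ from $\pi z_i$. Lemma 2.2 gives $p$ on piece $i$ and $q$ on piece $j$ with $\pi p\in J$ and $d(p,q)\le R_0(40/\eta)$. The vertex $z_i$ lies between $p$ and $q$ on a geodesic, so $\rho(p,z_i)\le R_0(40/\eta)+D$. This is impossible for large $\ell$, which proves the claim.

The closed edge path $J_1\cdots J_kJ_0$ in the tree can be reduced to a point by deleting backtracks. This pairs its edges without crossings. Paired edges are the same edge of $T$ and lie on different segments $J_i$.

Join $i$ to $j$ if some edge of $J_i$ is paired with an edge of $J_j$. The resulting simple graph on $k+1$ vertices is outerplanar, so it has at most $2k$ edges. Therefore
$$\sum_{i=1}^k|J_i|\le|J_0|+2\cdot2k\cdot\eta\ell/8 .$$
Passing from $d_T$ to $\rho$ costs at most $k\Delta$, which is at most $\eta k\ell/2$ for large $\ell$. ∎

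The first part of the next lemma is the usual extension lemma; compare [Ya].

**Lemma 3.2.** *There are constants $c,C_0>0$ and a three-element set $F\subset G$, with $\rho(f)\ge4(c+\delta)$ for all $f\in F$, such that the following hold.*

1. *For all $g,h\in G$, some $f\in F$ satisfies $(g^{-1}|f)_1\le c$ and $(f^{-1}|h)_1\le c$.*
2. *Put $c'=2c+3\delta$, and let $J\subset T$ be a segment. There are at most $C_0(|J|+1)$ elements $y\in G$ such that, for some $f\in F$, both $\pi y$ and $\pi(yf)$ are within $c'$ of $J$.*

*Proof.* Take three pairwise independent loxodromic elements $a_1,a_2,a_3$ for the action on $X$. Choose $c$ with $(a_i^m|a_j^{m'})_1\le c-\delta$ for all $i\ne j$ and $m,m'\in\mathbb Z$. Let $W',N$ be the acylindricity constants for $2c'+\Delta$. Put $F=\{a_1^m,a_2^m,a_3^m\}$, with $m$ so large that $\rho(f)\ge\max\{W',4(c+\delta)\}$ on $F$.

By (2), each of the two conditions in part 1 fails for at most one $f$. This proves part 1.

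For part 2, fix $f$ and vertices $v,v'$ of $J$. Suppose that both $y_0$ and $y$ are mapped within $c'$ of $v$, and both $y_0f$ and $yf$ within $c'$ of $v'$. Then $y_0^{-1}y$ moves $1$ and $f$ by at most $2c'+\Delta$. So there are at most $N$ such elements $y$. Only pairs with $d_T(v,v')\le\rho(f)+2c'$ occur, and there are $O(|J|+1)$ of these. ∎

**Proposition 3.3.** *There are $\varepsilon\in(0,1)$ and $\theta\in(1,\lambda)$ such that the sets*
$$E_n=\{g\in\Sigma_n:\rho(g)\le\varepsilon n\}$$
*satisfy $\#E_n=O(\theta^n)$.*

*Proof.* Put $C_1=2D+\max_{f\in F}|f|$. Choose $\varepsilon\in(0,1)$ so that
$$12e\,C_0(D+1)\lambda^{C_1}\varepsilon\le\tfrac12 .$$
Then choose a large integer $\ell$, depending on $\varepsilon$. Let $n\ge\ell$ and $k=\lfloor n/\ell\rfloor$.

*Insertion.* For each $g\in E_n$ fix a geodesic of length $n$ from $1$ to $g$. Choose integers $t_i\in[(i-1)\ell,i\ell)$ for $1\le i\le k$. There are $\ell^k$ choices. Cutting at these times writes $g=g_0g_1\cdots g_k$, with pieces of length at most $2\ell$. Lemma 3.1 with $\eta=\varepsilon/4$ gives
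$$\sum_i\rho(g_i)\le\varepsilon n+\varepsilon k\ell\le3\varepsilon k\ell .$$

Put $y_1=g_0$. For $1\le i\le k$, choose $f_i$ by Lemma 3.2(1) for the pair $(y_i,g_i)$, and put $y_i'=y_if_i$ and $y_{i+1}=y_i'g_i$. The output $\hat g=y_{k+1}$ satisfies
$$|\hat g|\le n+C_1k,\qquad\rho(\hat g)+1\le4\varepsilon k\ell ,$$
where the second inequality holds because $\ell$ is large.

*The inserted elements can be located from $\hat g$.* By construction $(1|y_i')_{y_i}\le c$ and $(y_i|y_{i+1})_{y_i'}\le c$. The first inequality gives $(1|y_i)_{y_i'}\ge\rho(f_i)-c>c+\delta$. So (2) gives $(1|y_{i+1})_{y_i'}\le c+\delta$.

Thus every term $x$ of the sequence $y_1,y_1',y_2,y_2',\dots,y_{k+1}$ and its successor $x^+$ satisfy
$$(x|x^+)_1\ge\rho(x)-c-\delta .$$
Along this sequence, $\rho$ alternately increases by at least $2c+4\delta$ and decreases by at most $c+\delta$. In particular $\rho(y_i)$ is strictly increasing.

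It also follows that all consecutive Gromov products at $1$, from the term $x$ onwards, are at least $\rho(x)-2c-2\delta$. The tree inequality in (2) gives $\langle x|\hat g\rangle_1\ge\rho(x)-c'$. So $\pi x$ is within $c'$ of $[\pi1,\pi\hat g]$.

*Counting.* Fix $\hat g$. By Lemma 3.2(2), the elements $y_1,\dots,y_k$ lie in a set of size at most $4C_0\varepsilon k\ell$ determined by $\hat g$. Their order is determined by $\rho$. So there are at most $(4eC_0\varepsilon\ell)^k$ possibilities for them, and at most $3^k$ for the $f_i$.

These data determine all the $g_i$, and hence $g$. A geodesic visits any element at most $D+1$ times, so each $t_i$ then has at most $D+1$ possible values. Therefore
$$\#E_n\cdot\ell^k\le\big(12eC_0(D+1)\varepsilon\ell\big)^k\,\#B_{n+C_1k}.$$
Since $\#B_m=\lambda^{m+o(m)}$, we obtain $\#E_n\le2^{-k}\lambda^{n+o(n)}$. ∎

## 4. Pivots

Put $\alpha=\varepsilon/4$. From now on, fix an integer $\ell$ for which Lemma 3.1 holds with $\eta=\alpha/2$.

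The *blocks* of a geodesic $(x_0,\dots,x_n)$ are the subpaths from $x_{(i-1)\ell}$ to $x_{i\ell}$, for $1\le i\le\lfloor n/\ell\rfloor$. Fewer than $\ell$ steps may be left over at the end. Block $i$ has *weight* $\rho_i=\rho(x_{(i-1)\ell},x_{i\ell})$. An interval $I$ of consecutive blocks is *fast* if
$$\sum_{i\in I}\rho_i\ge\alpha\ell\cdot\#I .$$
A block is a *pivot* if every interval that begins or ends with it is fast.

**Lemma 4.1.**

1. *The geodesics of length $n$ from $1$ with at most two pivots have $O(\theta^n)$ distinct endpoints.*
2. *Fix a block of a geodesic $P$. Let $P^-$ be the initial subpath ending with this block and $P^+$ the terminal subpath beginning with it. The block is a pivot of $P$ if and only if it is a pivot of both $P^-$ and $P^+$. In that case the pivots of $P$ are exactly the pivots of $P^-$ together with those of $P^+$.*
3. *There is a constant $K$ such that every subpath of a geodesic that starts at a vertex of a pivot, running in either direction, is $K$-escaping.*

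*Proof.* (1) The blocks that are not pivots are covered by intervals that are not fast. A minimal subcover contains each block at most twice. So these blocks have total weight at most $2\alpha n=\varepsilon n/2$. Hence $\rho(x_0,x_n)\le\varepsilon n/2+3\ell$. For large $n$ the endpoint therefore lies in $E_n$, and Proposition 3.3 applies.

(2) The first assertion is the definition. Suppose the given block $j$ is a pivot, and let $i<j$ be a pivot of $P^-$. An interval $[i,m]$ with $m>j$ is the disjoint union of the fast intervals $[i,j-1]$ and $[j,m]$, so it is fast. Thus $i$ is a pivot of $P$. The argument for $P^+$ is symmetric. Conversely, a pivot of $P$ is a pivot of whichever of $P^\pm$ contains it.

(3) By Lemma 3.1, the endpoints of a fast interval of $m$ blocks are at $\rho$-distance at least $\alpha\ell m/2$. Consider a subpath of length $t\ge2\ell$ starting in a pivot. Its endpoints are within $\ell$ steps of those of a fast interval spanning at least $t-\ell$ steps. So they are at $\rho$-distance at least $\alpha(t-\ell)/2-2\ell$. ∎

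Fix $K\geq1$ as in Lemma 4.1(3) for Sections 5 and 6.

## 5. Purely exponential growth

*Proof of Theorem A.* The lower bound follows from (1). For the upper bound, let $H_m$ be the set of endpoints of those geodesics of length $m$ from $1$ that are $K$-escaping and whose reverses are $K$-escaping. Put
$$h_n=\max_{0\le m\le n}\lambda^{-m}\#H_m .$$
This sequence is nondecreasing, $h_n\ge1$, and $h_n=e^{o(n)}$.

*Step 1: $h_n$ controls the balls.* Consider a geodesic $(x_0,\dots,x_n)$ from $1$ whose first and last pivots are the blocks $j\le j'$. By Lemma 4.1:

- the subpath from $x_0$ to $x_{j\ell}$ has exactly one pivot;
- the subpath from $x_{(j-1)\ell}$ to $x_{j'\ell}$ is $K$-escaping from both ends;
- the subpath from $x_{(j'-1)\ell}$ to $x_n$ has exactly one pivot.

Their lengths $i,m,i'$ add up to $n+2\ell$. The endpoint $x_n$ is determined by the group elements represented by these three subpaths and by the blocks $j$ and $j'$. There are boundedly many possible blocks. Including geodesics without pivots, we get
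$$\#\Sigma_n\le C\theta^n+C\sum_{\substack{i+m+i'=n+2\ell\\ m\le n}}\theta^{i+i'}\#H_m\le C\lambda^nh_n ,$$
because $\theta<\lambda$. Summing gives
$$\#B_n\le C\lambda^nh_{n+D}. \tag{3}$$

*Step 2: concatenation is boundedly many-to-one.* Given $g,g'\in H_m$, choose $f\in F$ by Lemma 3.2(1) for the pair $(g,g')$, and form $w=gfg'\in B_{2m+C}$. We have
$$(f|fg')_1=\rho(f)-(f^{-1}|g')_1>c+\delta,\qquad (g^{-1}|f)_1\le c .$$
So (2) gives $(1|w)_g=(g^{-1}|fg')_1\le c+\delta$.

There is a $K$-escaping path from $g$ to $1$. There is also a uniformly escaping path from $g$ to $w$: follow a fixed path for $f$, then an escaping geodesic for $g'$. By Lemma 2.4(1), every geodesic from $1$ to $w$ passes within a uniform distance $R$ of $g$.

Fix one such geodesic for each $w$. Since $\big||g|-m\big|\le D$, the vertex near $g$ has index within $R+2D$ of $m$. So for a given $w$ there are boundedly many possibilities for $g$. The elements $w,g,f$ determine $g'$. Hence
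$$(\#H_m)^2\le C\,\#B_{2m+C}. \tag{4}$$

*Step 3.* By (3) and (4), there are positive integers $C_2,C_3$ with $h_n^2\le C_2\,h_{2n+C_3}$ for all $n$. Put $n_0=n$ and $n_{i+1}=2n_i+C_3$. Then
$$n_i\le2^i(n+C_3),\qquad h_{n_i}/C_2\ge(h_n/C_2)^{2^i}.$$
If $h_n>C_2$ for some $n$, this contradicts $h_m=e^{o(m)}$. So $h_n\le C_2$ for all $n$, and (3) finishes the proof. ∎

*Proof of Corollary C.* Let $k_n$ be the number of conjugacy classes meeting $B_n$. Ding and Yang [DY2] prove that $k_n\asymp\#B_n/n$ for every finite symmetric generating set of an acylindrically hyperbolic group. By Theorem A, $k_n\asymp\lambda^n/n$. Hence
$$\sum_n k_nt^n\asymp\log\frac1{1-\lambda t}\qquad\text{as } t\uparrow1/\lambda .$$
An algebraic function has a Puiseux expansion at $1/\lambda$, so it cannot grow logarithmically there. ∎

## 6. A renewal equation for the growth series

In this section $d$ is the word metric of $S$ and $D=0$. So geodesics are ordinary geodesics of the Cayley graph, and $\Sigma_n$ is the sphere.

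Order $S$. The *normal form* of an element is its lexicographically first geodesic word. The set $\mathcal L$ of normal forms is in bijection with $G$ and is closed under taking subwords. We write $\bar u$ for the element represented by a word $u$, and we identify words with paths from $1$.

Call $u\in\mathcal L$ *closed* if its length is a positive multiple of $\ell$ and its last block $a(u)$ is a pivot. For closed $u$, define
$$\mathcal C(u)=\{v:\ uv\in\mathcal L\text{ and the last block of }u\text{ is a pivot of }uv\}.$$
The *state* of $u$ is the pair $\sigma(u)=(a(u),\mathcal C(u))$.

**Proposition 6.1.** *There are only finitely many states.*

*Proof.* Let $u$ be closed and put $x=\bar u$. By Lemma 4.1(2), $v\in\mathcal C(u)$ if and only if both of the following hold:

(i) $a(u)v\in\mathcal L$, and the first block of $a(u)v$ is a pivot of that word;

(ii) $uv\in\mathcal L$.

Condition (i) depends only on $a(u)$ and $v$.

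Let $R_2=R_2(K,a_K)$ and $R=\max\{2R_2,R_3(K)\}$, with the constants of Lemma 2.4. Define a function on $B_R$ by
$$\beta_u(h)=\begin{cases}-\tfrac12&\text{if }|xh|=|x|\text{ and the normal form of }xh\text{ precedes }u,\\ |xh|-|x|&\text{otherwise.}\end{cases}$$
There are finitely many possible pairs $(a(u),\beta_u)$. So it suffices to show that, when (i) holds, (ii) is equivalent to
$$\beta_u(h)+|h^{-1}\bar v|\ge|v|\qquad\text{for all }h\in B_R. \tag{5}$$

Suppose $uv\in\mathcal L$. The triangle inequality gives $|xh|-|x|+|h^{-1}\bar v|\ge|v|$. If $\beta_u(h)=-\frac12$, equality is impossible. Indeed, the normal forms of $xh$ and $h^{-1}\bar v$ would then concatenate to a geodesic word for $x\bar v$ preceding $uv$. So (5) holds.

Conversely, suppose (i) holds and $uv\notin\mathcal L$. Let $P$ run from $x$ back to $1$ along $u$, and let $P'$ run from $x$ to $x\bar v$ along $v$. Both paths are $K$-escaping, by Lemma 4.1(3) applied to $u$ and to $a(u)v$.

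*Case 1: $(1|x\bar v)_x>a_K$.* Lemma 2.4(2) gives $s,s'\le R$ with $d(P(s),P'(s'))<s+s'$. Put $h=x^{-1}P(s)\in B_R$. Then $\beta_u(h)=-s$ and
$$|h^{-1}\bar v|<(s+s')+(|v|-s')=s+|v| .$$
So (5) fails.

*Case 2: $(1|x\bar v)_x\le a_K$.* By Lemma 2.4(1), the normal form $w$ of $x\bar v$ passes through a vertex $xh$ with $|h|\le R_2$. If $|w|<|u|+|v|$, then $|xh|+|h^{-1}\bar v|<|x|+|v|$, and (5) fails.

Otherwise write $w=u'v'$ with $|u'|=|u|$ and $|v'|=|v|$. The index of $xh$ on $w$ is within $R_2$ of $|u|$, so $\bar u'=xh'$ with $|h'|\le2R_2$. If $u'=u$, then $v'$ and $v$ are normal forms of the same element, so $w=uv$, which is excluded. As $w$ precedes $uv$, it follows that $u'$ precedes $u$. Thus $\beta_u(h')=-\frac12$ and $|h'^{-1}\bar v|=|v|$. Again (5) fails. ∎

Let $\sigma=(a,\mathcal C)$ be a state.

- A *link from $\sigma$* is a word $v\in\mathcal C$ whose length is a positive multiple of $\ell$, such that the pivots of $av$ are exactly its first and last blocks.
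- An *ending from $\sigma$* is a word $v\in\mathcal C$, possibly empty, such that the first block of $av$ is its only pivot.
- An *opening* is a closed word with exactly one pivot.

**Lemma 6.2.** *If $u$ is closed and $v$ is a link from $\sigma(u)$, then $uv$ is closed, and $\sigma(uv)$ depends only on $\sigma(u)$ and $v$.*

*Proof.* Let $a'$ be the last block of $v$. Lemma 4.1(2) shows that $uv$ is closed, with $a(uv)=a'$. We claim that
$$\mathcal C(uv)=\{v':\ vv'\in\mathcal C(u)\text{ and the first block of }a'v'\text{ is a pivot of }a'v'\}.$$
If $v'\in\mathcal C(uv)$, then by Lemma 4.1(2) every pivot of $uv$ remains a pivot of $uvv'$. So $v'$ belongs to the right side. Conversely, if $v'$ belongs to the right side, then $uvv'\in\mathcal L$. The block $a'$ is a pivot of both $uv$ and $a'v'$, hence of $uvv'$. This proves the claim, and the right side depends only on $\sigma(u)$ and $v$. ∎

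We say that the link $v$ *leads from* $\sigma(u)$ *to* $\sigma(uv)$.

*Proof of Theorem B.* Define the following generating functions, in which a word $v$ has weight $z^{|v|}$:

- $\mathcal G_0(z)$ counts the words of $\mathcal L$ without pivots;
- $U_\sigma(z)$ counts the openings with state $\sigma$;
- $M_{\sigma\tau}(z)$ counts the links leading from $\sigma$ to $\tau$;
- $V_\sigma(z)$ counts the endings from $\sigma$.

By Proposition 6.1, $U$ is a finite row vector, $M$ a finite square matrix, and $V$ a finite column vector. Each word counted, after prefixing one block in the last two cases, is a word of $\mathcal L$ with at most two pivots. Words of $\mathcal L$ are determined by their endpoints. So by Lemma 4.1(1), **all these series converge for $|z|<1/\theta$**. Also $M(0)=0$.

Cut a word of $\mathcal L$ after each of its pivots. By Lemmas 4.1(2) and 6.2, a word with at least one pivot becomes an opening, followed by a sequence of successive links, followed by an ending. Conversely, by the same lemmas, every such sequence concatenates to a word of $\mathcal L$ whose pivots are exactly the blocks preceding the cuts. This is a bijection, and it gives
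$$\mathcal G(z)=\mathcal G_0(z)+U(z)\,\big(I-M(z)\big)^{-1}\,V(z). \tag{6}$$
Since $\det(I-M(0))=1$, the right side is meromorphic on $|z|<1/\theta$, and $1/\theta>1/\lambda$.

*The poles on $|z|=1/\lambda$ are simple.* By Theorem A, $|\mathcal G(z)|\le C/(1-\lambda|z|)$ for $|z|<1/\lambda$. This excludes poles of higher order.

*Their location.* Each entry of $\sum_jM(z)^j$ counts distinct words of $\mathcal L$, because the factorization into links can be read from the pivots. So this series converges at every $z=t\in(0,1/\lambda)$, and $M(t)$ has spectral radius less than $1$. By continuity, $M(1/\lambda)$ has spectral radius at most $1$.

An entry of $M$ that vanishes at $1/\lambda$ vanishes identically. So we can order the states to make $M(z)$ block triangular, with each diagonal block either zero or irreducible at $z=1/\lambda$.

Let $\zeta/\lambda$ be a pole with $|\zeta|=1$. By (6), some irreducible diagonal block $M'$ has eigenvalue $1$ at $\zeta/\lambda$. Entrywise, $|M'(\zeta/\lambda)|\le M'(1/\lambda)$. So $M'(1/\lambda)$ has spectral radius exactly $1$.

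We use Wielandt's theorem [HJ, Theorem 8.4.5] in the following form. If $A$ is nonnegative and irreducible, $|A'|\le A$ entrywise, and the spectral radius of $A$ is an eigenvalue of $A'$, then $A'$ is conjugate to $A$ by a diagonal unitary matrix. Hence $M'(\zeta/\lambda)^j$ and $M'(1/\lambda)^j$ have the same diagonal entries for every $j$.

Choose $j\ge1$ and a nonzero diagonal entry $\psi(z)$ of $M'(z)^j$. This power series has nonnegative coefficients and no constant term, and $\psi(\zeta/\lambda)=\psi(1/\lambda)$. So $\zeta^m=1$ for each exponent $m\geq 1$ that occurs in $\psi$. Thus $\zeta$ is a root of unity.

*Asymptotics.* There are finitely many poles on $|z|=1/\lambda$. Subtracting their principal parts $b_\zeta/(1-\lambda z/\zeta)$ from $\mathcal G$ leaves a function holomorphic on a disc of radius greater than $1/\lambda$. Cauchy's estimate gives
$$\#\Sigma_n=c_n\lambda^n+O(\lambda_0^n),\qquad c_n=\sum_\zeta b_\zeta\zeta^{-n},$$
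for some $\lambda_0<\lambda$. The sequence $c_n$ is periodic. Sphere sizes are submultiplicative, so $\#\Sigma_n\ge\lambda^n$. Hence $c_n$ is real and $c_n\ge1$. ∎

## 7. Sublinearly Morse directions

We return to a general geometric action, with $S=B_{2r+1}$ and $D=2r+1$.

Let $\kappa:[0,\infty)\to[1,\infty)$ be nondecreasing, concave and sublinear. Then $\kappa$ is subadditive, and $\kappa(at)\le a\kappa(t)$ for $a\ge1$.

A geodesic ray $\gamma$ from $o$ is *$\kappa$-Morse* if every point $z$ of every quasi-geodesic segment with endpoints on $\gamma$ satisfies
$$d_Z(z,\gamma)\le m\,\kappa(d_Z(o,z)),$$
where $m$ depends only on $\gamma$ and the quasi-geodesic constants. This is the weak form of the definition, which is equivalent to the strong form; see [QRT] and [GQR, §2]. The boundary $\partial_\kappa Z$ built from these rays is a quasi-isometry invariant [QRT].

An *approximating path* for $\gamma$ is a sequence $x_0=1,x_1,x_2,\dots$ with $d_Z(x_to,\gamma(t))\le r$. It is an infinite geodesic in the sense of Section 2. Call an infinite path $P$ from $1$ *$\kappa$-straight* if for some $K$
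$$t-s\le K\rho(P(s),P(t))+K\kappa(t)\qquad\text{for all }s\le t .$$

**Lemma 7.1.** *Let $P$ be $\kappa$-straight, and let $Q$ be a $K'$-tame path from $P(a)$ to $P(b)$, where $a\le b$. With $C$ depending only on $K,K'$ and $\kappa$:*

1. *each $P(u)$ with $a\le u\le b$ is within $C\kappa(u)$ of $Q$;*
2. *each vertex $q$ of $Q$ is within $C\kappa(|q|)$ of some $P(u)$ with $u\le C(|q|+1)$.*

*In particular, a geodesic ray with a $\kappa$-straight approximating path is $\kappa$-Morse.*

*Proof.* For $s\le u\le t$, subadditivity and sublinearity give
$$K\kappa(t)\le K\kappa(u)+\tfrac12(t-s)+C .$$
So $t-s\le2K\rho(P(s),P(t))+C\kappa(u)$. Lemma 2.3 gives a vertex $q_u\in Q$ within $C\kappa(u)$ of $P(u)$. This proves part 1.

If $a<b$, take $q_a$ and $q_b$ to be the endpoints of $Q$. Every vertex $q$ of $Q$ lies between $q_u$ and $q_{u+1}$ for some $u$. By tameness, $d(q,P(u))\le C\kappa(u)$. If $a=b$, the same bound holds with $u=a$, since $Q$ has bounded length. Straightness with $s=0$ gives $u\le C|q|+C\kappa(u)$. Hence $u\le C(|q|+1)$ and $\kappa(u)\le C\kappa(|q|)$. This proves part 2.

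For the last assertion, sample a quasi-geodesic with endpoints on the ray at unit time intervals. Approximate the sampled points by orbit points, and join consecutive ones by geodesics in $G$. This gives a uniformly tame path at uniformly bounded Hausdorff distance from the quasi-geodesic, and its endpoints can be taken on the approximating path. Now apply part 2. ∎

### Patterson–Sullivan measures

The horofunction boundary of $Z$ consists of the limits
$$\xi=\lim_n\big(d_Z(\cdot,z_n)-d_Z(o,z_n)\big),\qquad z_n\to\infty .$$
A geodesic ray $\gamma$ from $o$ goes *towards* $\xi$ if $\xi(\gamma(t))=-t$ for all $t$. Any subsequential limit of segments $[o,z_n]$ is such a ray.

A *Patterson–Sullivan measure* is a Borel probability measure $\nu$ on this boundary with
$$\frac{d(g_*\nu)}{d\nu}(\xi)=\lambda^{-\xi(go)}\qquad(g\in G).$$
Such measures exist by Patterson's construction.

*Proof of Theorem D(1).* Put $O(g)=\{\xi:\xi(go)\le-|g|+2r\}$. Since $g_*\nu$ is a probability measure,
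$$\nu(O(g))\le\lambda^{2r-|g|}.$$
Let $\Omega_{s,m}$ be the union of the sets $O(gh)$ over all $g\in\Sigma_s$ and $h\in E_m$ with $gh\in\Sigma_{s+m}$. By Theorem A and Proposition 3.3,
$$\nu(\Omega_{s,m})\le C\lambda^s\theta^m\lambda^{-(s+m)}=C(\theta/\lambda)^m .$$
For large $A$, this is summable over all pairs with $s\ge0$ and $m\ge A\log(e+s)$. By the Borel–Cantelli lemma, almost every $\xi$ lies in only finitely many of the corresponding sets.

Fix such a $\xi$, a ray towards it, and an approximating path $(x_t)$. Then $\xi\in O(x_t)$ for all $t$. If $s\le t$ and $\rho(x_s,x_t)\le\varepsilon(t-s)$, then $\xi\in\Omega_{s,t-s}$, and so $t-s\le A\log(e+s)+C(\xi)$. Thus $(x_t)$ is $\kappa$-straight for $\kappa(t)=\log(e+t)$. Lemma 7.1 completes the proof. ∎

### Random walks

Let $w_n=g_1\cdots g_n$ be the $\mu$-random walk. We use two known results.

- **Linear progress** [MT, Theorem 1.2]. For a non-elementary random walk with finite first moment on a separable hyperbolic space, here $X$, the ratio $\rho(w_n)/n$ converges almost surely to a positive constant. If the support is finite, then $\mathbb P(\rho(w_n)\le an)$ decays exponentially for some $a>0$.
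- **The ray criterion** [QRT, Theorem 6.2], as stated in [GQR, §8]. Assume that orbits in $Z$ grow at most exponentially, that $\mu$ has finite first moment, and that its support generates a non-amenable group as a semigroup. Suppose that almost surely there is a $\kappa$-Morse geodesic ray $\gamma$ with $d_Z(w_no,\gamma)=o(n)$. Then almost every sample path converges to a point of $\partial_\kappa Z$, and $\partial_\kappa Z$ with the hitting measure is the Poisson boundary.

*Proof of Theorem D(2).* Join $w_{n-1}$ to $w_n$ by a path of length $\lfloor|g_n|\rfloor+1$, and let $P$ be the concatenation. We first show that $P$ is almost surely $\kappa$-straight for a deterministic $\kappa$.

By linear progress, the law of large numbers, and the fact that $|g_n|=o(n)$ almost surely, there is a constant $a>0$ such that almost surely
$$\phi(t):=\max_{u\le t}|\rho(P(u))-au|=o(t).$$
Choose $t_j\uparrow\infty$ such that, with probability at least $1-2^{-j}$, we have $\phi(t)\le t/j$ for all $t\ge t_j$. Put
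$$\kappa(t)=1+\inf_{j\ge1}(t/j+t_j).$$
This function is nondecreasing, concave and sublinear, and $\kappa(t)\ge t/j$ on $[t_j,t_{j+1})$. By Borel–Cantelli, almost surely $\phi(t)\le\kappa(t)$ for all large $t$. Since
$$a(t-s)\le\rho(P(s),P(t))+2\phi(t),$$
the path $P$ is $\kappa$-straight.

If $\mu$ has finite support, apply Borel–Cantelli instead to the events $\rho(w_s,w_{s+m})\le a'm$ with $m\ge A\log(e+s)$, for small $a'$ and large $A$. This shows that $P$ is almost surely $\kappa$-straight for $\kappa(t)=\log(e+t)$.

Let $\gamma$ be a subsequential limit of geodesic segments $[o,P(n)o]$ in $Z$, and let $(x_t)$ be an approximating path for $\gamma$. Apply Lemma 7.1 to geodesics in $G$ that approximate these segments, and pass to the limit. We find that
$$d_Z(P(u)o,\gamma)\le C\kappa(u)\qquad\text{for all }u. \tag{7}$$
We also find that for each $t$ there is $u_t\le C(t+1)$ with $d(x_t,P(u_t))\le C\kappa(t)$. For $s\le t$, straightness of $P$ then gives
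$$t-s\le\Lambda|u_t-u_s|+C\kappa(t)\le C\rho(x_s,x_t)+C\kappa(t).$$
So $(x_t)$ is $\kappa$-straight, and $\gamma$ is $\kappa$-Morse by Lemma 7.1.

Finally, $w_n$ occurs on $P$ at time $O(n)$. So (7) gives $d_Z(w_no,\gamma)=o(n)$, and the ray criterion applies. ∎
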